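\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\O{{\mathcal{O}}}
\def\E{{\mathcal{E}}}

\begin{document}
\title[Fixed components of the bicanonical system]{Fixed components of the bicanonical system for surfaces with $p_g=0$ and $K^2=1,2,3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Among minimal complex surfaces of general type, only those with $p_g=0$ and $K^2\le 3$ can have a curve in the base locus of $|2K|$. We prove that there is no such curve when $K^2=3$, and that it must be a $(-2)$-curve when $K^2\le 2$. Hence the bicanonical system of every canonical model has finite base locus. We also construct a surface with $K^2=2$ whose bicanonical system has a fixed component.
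\end{abstract}

\maketitle

\section{Introduction} \label{s1}

A \textit{bicanonical fixed component} of a minimal complex surface of general type $S$ is an irreducible curve contained in every member of $|2K|$. The study of the base locus of $|2K|$ goes back to Bombieri \cite{B73}. This locus is empty if $K^2\ge 5$ or $p_g>0$, by work of Reider, Francia, and Catanese--Ciliberto \cite{R88,F91,CC91}; see \cite{C97} for an account. For $p_g=0$ and $K^2=4$, Weng \cite{W95} excluded fixed $(-2)$-curves, and Langer \cite{L00} proved that there are no fixed components. For $p_g=0$ and $K^2=1$, Miyaoka \cite{M76} showed that a fixed component is a $(-2)$-curve.

To our knowledge the cases $p_g=0$ and $K^2=2,3$ have remained open (cf. \cite{MP02}). Mendes Lopes and Pardini \cite{MP08} found surfaces with $K^2=2$ and two isolated base points, but we know of no earlier example with a fixed component. We settle both cases.

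\begin{theorem} \label{main}
Let $S$ be a minimal complex surface of general type.
\begin{enumerate}
\item Every fixed component of $|2K|$ is a $(-2)$-curve. Equivalently, the bicanonical system of the canonical model of $S$ has finite base locus.
\item If $K^2\ge 3$, or if $K^2=2$ and $\pi_1(S)$ is cyclic, then $|2K|$ has no fixed component.
\end{enumerate}
Moreover, there is a minimal surface of general type with $K^2=2$ such that $|2K|$ has a fixed component.
\end{theorem}

The main case is $K^2=3$. There a fixed component leads to a pencil of stable rank two bundles with $c_1^2=4c_2$, and so Bogomolov's inequality gives no contradiction. By Donaldson's theorem these bundles are projectively flat. The use of that theorem in the borderline case of Reider's method is due to Kotschick \cite{K94}. We compare the second fundamental forms of two bundles in the pencil, in the spirit of the Castelnuovo--de Franchis theorem. This produces a fibration whose multiple fibers violate Arakelov's inequality.

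In \S \ref{s2} we set up this method. In \S \ref{s3}, \S \ref{s4} and \S \ref{s5} we treat $K^2=1,2,3$ respectively; the example is in \S \ref{example}. In \S \ref{s6} we assemble the proof of Theorem \ref{main} and tabulate the outcome.

\subsection*{Notation}

We work over $\C$. The canonical divisor of $S$ is $K$. Linear and numerical equivalence are written $\sim$ and $\equiv$. A fibration has connected fibers. A curve and its strict transform have the same name. We often use that $D^2+K\cdot D$ is even, and the index theorem: $K^2D^2\le (K\cdot D)^2$, with $D^2<0$ if $D>0$ and $K\cdot D=0$.

\section{The borderline case of Reider's method} \label{s2}

Unless we say otherwise, $S$ is a minimal surface of general type with $p_g=0$. Then $q=0$, $h^0(2K)=K^2+1$, and $H^1(2K)=H^1(-K)=0$; see \cite[VII]{BHPV04}.
\bigskip

\textbf{Numerical invariants.} Write $|2K|=|M|+V$, where $V$ is the fixed part. The divisor $M$ is nef, and $h^0(M)=K^2+1$. We call $[K\cdot M,M^2]$ the \textit{type} of $S$. All components of $V$ are $(-2)$-curves if and only if $K\cdot V=0$.

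We need two theorems of Xiao. The first says that for $K^2\ge 2$ the image $\Sigma$ of the bicanonical map $\varphi$ is a surface \cite{X85a}. In that case
\begin{equation} \label{degree}
M^2\ \ge\ \deg \varphi \cdot \deg \Sigma,
\end{equation}
with equality if and only if $|M|$ has no base points. The second says that if $p_g=0$ and $S$ has a fibration of genus $2$, then $K^2\le 2$ \cite{X85b}.

\begin{lemma} \label{adjoint}
The following hold.
\begin{enumerate}
\item For $C\in |M|$, we have $\O_C(M)\not\simeq \O_C(K)$.
\item There is no birational morphism $g\colon S\to X$ to a normal Gorenstein surface with $g^*K_X\sim M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K\sim (M-K)+V$ and $p_g=0$, we have $H^0(M-K)=0$. The sequence
$$0\to \O_S(-K)\to \O_S(M-K)\to \O_C(M-K)\to 0$$
gives $H^0(\O_C(M-K))=0$, which proves (1). In (2), as $K$ is nef, the negativity lemma gives $K\sim g^*K_X-\Delta$ with $\Delta\ge 0$ integral. Then $M-K\sim\Delta$, a contradiction.
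\end{proof}
\bigskip

\textbf{Stable extensions.} Given a divisor $L$ and a class $e\in H^1(-L)$, let
$$0\to \O_S\to \E_e\to \O_S(L)\to 0$$
be the corresponding extension. It has $c_1=L$ and $c_2=0$. We say that a bundle is \textit{stable} if it is slope stable for some ample divisor. A stable rank two bundle satisfies Bogomolov's inequality $c_1^2\le 4c_2$. If equality holds, then it has a \textit{projectively flat} Hermitian metric, that is, one whose curvature is a scalar $2$-form times the identity. This follows from Donaldson's theorem \cite{D85} and the equality case of L\"ubke's inequality \cite[IV\S4]{Ko87}.

\begin{lemma} \label{stable}
Assume $0<K\cdot L\le 3$. Assume also that there is no divisor $D>0$ with $K\cdot D\le 1$ and $D^2\ge L\cdot D$. Then $\E_e$ is stable for every $e\ne 0$.
\end{lemma}

\begin{proof}
Suppose that $\O_S(A)\subset \E_e$ is saturated and $2K\cdot A\ge K\cdot L$. As $K\cdot A>0$, this subsheaf is not contained in $\O_S$. Hence $A\sim L-D$ with $D\ge 0$, and $D\ne 0$ because $e\neq 0$. We have $2K\cdot D\le K\cdot L\le 3$. Also $0=c_2(\E_e)\ge A\cdot D=L\cdot D-D^2$. This contradicts the hypothesis.

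Since $K$ is nef, it follows that $K\cdot(2A-L)\le -1$ for every invertible subsheaf $\O_S(A)\subset\E_e$. Fix an ample divisor $H$. The numbers $H\cdot(2A-L)$ are bounded above, and so $\E_e$ is slope stable for $mK+H$ when $m\gg 0$.
\end{proof}
\bigskip

\textbf{Fixed $(-2)$-curves.} The first assertion below is a standard application of Reider's method; cf. \cite{W95,L00}.

\begin{proposition} \label{nodal}
Assume that $K^2\in\{2,3\}$ and that $V$ contains a $(-2)$-curve. Then $K^2=2$, and $\pi_1(S)$ is not cyclic.
\end{proposition}

\begin{proof}
The curve lies over a singular point of the canonical model, and all bicanonical sections vanish at that point. Let $Z$ be its fundamental cycle. Then $\O_Z(2K)\simeq \O_Z$, and the restriction $H^0(2K)\to H^0(\O_Z)$ is zero. So $H^1(2K-Z)\ne 0$. By duality there is a class $0\ne e\in H^1(-L)$, where $L=K-Z$. We have $K\cdot L=K^2$ and $L^2=K^2-2$.

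Suppose that $D>0$ has $K\cdot D\le 1$ and $D^2\ge L\cdot D$. If $K\cdot D=0$, then $Z\cdot D\le 0$, and so $D^2\ge 0$. This is impossible. If $K\cdot D=1$, then $D^2\le -1$ and $Z\cdot D\ge 1-D^2$. Hence $(D+Z)^2\ge -D^2\ge 1$, while $K\cdot (D+Z)=1$. This contradicts the index theorem.

Therefore $\E_e$ is stable by Lemma \ref{stable}. Bogomolov's inequality gives $L^2\le 0$, so $K^2=2$ and $\E_e$ is projectively flat. Its monodromy $\pi_1(S)\to PU(2)$ fixes no point of $\P^1$, since otherwise $\E_e$ would split. Thus $\pi_1(S)$ is not cyclic.
\end{proof}
\bigskip

\textbf{Pencils of extensions.} The next proposition is the main tool for $K^2=3$.

\begin{proposition} \label{key}
Let $L$ be a divisor with $L^2=0$, $K\cdot L>0$, and $h^1(-L)\ge 2$. Assume that $\E_e$ is stable for every $e\ne 0$. Then
$$K^2+2K\cdot L\ge 8.$$
\end{proposition}

\begin{proof}
\textit{Step 1: twisted $1$-forms.} For each $e\ne 0$ choose a projectively flat metric on $\E_e$. Let $\eta_e$ be the second fundamental form of $\O_S\subset \E_e$. It is a $(1,0)$-form with values in $\mathcal{H}om(\O_S,\O_S(L))=\O_S(L)$. Its adjoint $\eta_e^*$ is a $(0,1)$-form with values in $\O_S(-L)$, and it represents $\pm e$.

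We apply the Gauss--Codazzi equations \cite[I\S6]{Ko87}. The off-diagonal part of the curvature of $\E_e$ vanishes, so $\bar\partial \eta_e=0$. That is,
$$\eta_e\in H^0(\Omega^1_S(L)).$$
The two diagonal entries are equal. They cancel in the curvature of the induced metric on $\mathcal{H}om(\O_S,\O_S(L))$, which is therefore $2\eta_e\wedge\eta_e^*$. So the semipositive form
$$\theta_e=\frac{i}{\pi}\,\eta_e\wedge\eta_e^*$$
represents $c_1(L)$. In particular $L$ is nef and $\eta_e\ne 0$.

For any two nonzero classes $e,e'$ we have $\int_S\theta_e\wedge\theta_{e'}=L^2=0$. The integrand is nonnegative, and it is positive wherever $\eta_e\wedge\eta_{e'}\ne 0$. Hence $\eta_e\wedge\eta_{e'}=0$.

Now fix $e\ne 0$ and a K\"ahler form $\kappa$. Since $\eta_e$ is holomorphic, the rule $\alpha\mapsto\int_S\eta_e\wedge\alpha\wedge\kappa$ defines a linear form on the Dolbeault group $H^1(-L)$. As $h^1(-L)\ge 2$, there is a class $e'\ne 0$ in its kernel. On the other hand $\int_S\eta_{e'}\wedge\eta_{e'}^*\wedge\kappa\ne 0$. So $\eta_e$ and $\eta_{e'}$ are linearly independent over $\C$.

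\textit{Step 2: a fibration.} Let $\Delta$ be the divisorial part of the zero scheme of $\eta_e$. Then $N=\O_S(\Delta-L)$ is the saturation of the image of $\eta_e\colon\O_S(-L)\to\Omega^1_S$. By Step 1, both $\eta_e$ and $\eta_{e'}$ are sections of $N(L)$, and so $h^0(\Delta)\ge 2$. The form $\theta_e$ vanishes at the points of $\Delta$, and so $L\cdot\Delta=0$.

The moving part of $|\Delta|$ is then nef, nonzero, and orthogonal to $L$. By the index theorem it has square zero and is numerically proportional to $L$. Since $q=0$, it is composed with a fibration $f\colon S\to\P^1$. Let $F$ be a general fiber. We obtain
$$L\equiv cF \quad (c>0), \qquad \Delta\sim F+\Delta',$$
where $\Delta'\ge 0$ is supported on fibers.

As $\int_F\theta_e=0$, the pullback of $\eta_e$ to $F$ is zero. Thus $N$ is also the saturation of $f^*\Omega^1_{\P^1}$ in $\Omega^1_S$. If $F_b$ denotes the fiber over $b$, this means that
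$$N\simeq\O_S\Big(-2F+\sum_b \big(F_b-(F_b)_{\mathrm{red}}\big)\Big).$$
It follows that $L\sim 3F+G$, where $G=\Delta'-\sum_b\big(F_b-(F_b)_{\mathrm{red}}\big)$.

\textit{Step 3: multiple fibers.} Let $m_b$ be the greatest common divisor of the multiplicities in $F_b$, and put
$$\delta=-2+\sum_b\Big(1-\frac1{m_b}\Big).$$
The divisor $G$ is orthogonal to every component of every fiber. By Zariski's lemma \cite[III\S8]{BHPV04}, $G=\sum_b l_bF_b$ with $l_b\in\frac1{m_b}\Z$. A component of multiplicity $n$ in $F_b$ has coefficient at least $1-n$ in $G$. So $l_b>-1$, and hence $l_b\ge -1+1/m_b$. Therefore
\begin{equation} \label{cdelta}
c=3+\sum_b l_b\ \ge\ 1-\delta.
\end{equation}

We claim that $2\delta\, K\cdot F\le K^2$. This is clear if $\delta\le 0$. If $\delta>0$, the orbifold $(\P^1,\{m_b\})$ is hyperbolic. A torsion-free normal subgroup of finite index $d$ in its fundamental group gives a Galois cover $B\to\P^1$ with ramification indices $m_b$ and $\deg K_B=d\delta$. The normalization $S'$ of $S\times_{\P^1}B$ is \'etale of degree $d$ over $S$. Arakelov's inequality says that $K_{S'/B}^2\ge 0$ for any relatively minimal fibration of genus at least $2$ \cite{Be82}. Here $K_{S'/B}^2=d(K^2-2\delta\,K\cdot F)$, and the claim follows.

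By the claim and \eqref{cdelta},
$$2K\cdot F\ \le\ 2(c+\delta)\,K\cdot F\ \le\ 2K\cdot L+K^2.$$
The number $K\cdot F$ is positive and even, so we are done unless $K\cdot F=2$. In that case $K\cdot(F_b/m_b)=2/m_b$ is even, so $m_b=1$ for all $b$. Then $\delta=-2$, and \eqref{cdelta} gives $K\cdot L\ge 6$.
\end{proof}

\section{$K^2=1$} \label{s3}

Here the equality $K\cdot V=0$ is due to Miyaoka \cite{M76}. We include a short proof.

Suppose $K\cdot V>0$. Then $K\cdot M\le 1$, and so the type is $[1,1]$. The pencil $|M|$ has one simple base point $x$. A general $C\in |M|$ is a smooth curve of genus $2$, with $\O_C(M)=\O_C(x)$. By adjunction $\O_C(K)=\O_C(x')$, where $x'$ is the hyperelliptic conjugate of $x$. Lemma \ref{adjoint}(1) gives $x\ne x'$.

Restricting $2K\sim M+V$ to $C$, we get $2x'\sim x+y$ for some point $y$. So $2x'$ moves, and $x'$ is a Weierstrass point. Then $x=x'$, a contradiction.

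\section{$K^2=2$} \label{s4}

Suppose $K\cdot V>0$, so that $K\cdot M\le 3$. We have $\Sigma=\P^2$, and $\deg\varphi\ge 2$ because $S$ is not rational. Thus $M^2\ge 2$ by \eqref{degree}. Parity and the index theorem leave the types $[2,2]$ and $[3,3]$. We exclude both, and then we construct a surface with $V\ne 0$.

\subsection{$[2,2]$}

By \eqref{degree}, $\varphi$ is a morphism of degree $2$. Its Stein factorization is $S\to X\to\P^2$, where $X$ is a normal double plane. A general member of $|M|$ has genus $3$, so the branch curve has degree $8$. Then $X$ is Gorenstein and $K_X$ is the pullback of a line. This contradicts Lemma \ref{adjoint}(2).

\subsection{$[3,3]$}

Two general members of $|M|$ meet in at least two points outside the base locus. So $|M|$ has at most one base point, where they meet transversally. Hence a general $C\in|M|$ is a smooth curve of genus $4$.

Put $A=M|_C$ and $B=K|_C$. Both have degree $3$, and $A+B\sim K_C$. Since $q=0$, the system $|A|$ is cut out by $|M|$, and $h^0(A)=2$. By Riemann--Roch $h^0(B)=2$. Lemma \ref{adjoint}(1) says that $A\not\sim B$.

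Assume that $C$ is not hyperelliptic. Then $|A|$ and $|B|$ embed $C$ in $\P^1\times\P^1$ as a curve of bidegree $(3,3)$. We have $H^0(\O(-1,2))=0$ and $H^1(\O(-4,-1))=0$, so $H^0(C,2B-A)=0$. But $2B-A\sim V|_C$ is effective, a contradiction.

Assume that $C$ is hyperelliptic. Then $|A|=g^1_2+x$ and $|B|=g^1_2+x'$, where $x$ and $x'$ are conjugate. So $x$ is the base point of $|M|$, and $\deg\varphi=2$. The involution defined by $\varphi$ is biregular, because $S$ is minimal of general type. It preserves $|M|$, and therefore it fixes $x$. It also restricts to the hyperelliptic involution of $C$. Thus $x=x'$ and $A\sim B$, a contradiction.

\subsection{A fixed $(-2)$-curve} \label{example}

We construct $S$ as the quotient of a bidouble cover by a free action of $(\Z/2\Z)^2$. For the general technique of singular bidouble covers, see \cite{Ca99}.
\medskip

\textbf{The branch curves.} Let $t,s$ be affine coordinates on $\P^1\times\P^1$. Put $a=t^2+t+1$ and $b=t^2-t+1$, and
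$$P=as^2+t^2s-bt^2, \qquad Q=-at^2s^2+t^2s+b.$$
The curves $D_1=\{P=0\}$ and $D_2=\{Q=0\}$ have bidegree $(4,2)$. Consider the commuting involutions
$$\sigma(t,s)=(1/t,-s), \qquad \tau(t,s)=(-t,1/s).$$
The functions $g_1=P/(ts)$ and $g_2=Q/(ts)$ satisfy
\begin{equation} \label{symmetry}
g_1\circ\sigma=g_2/t^2, \quad g_2\circ\sigma=g_1/t^2, \quad g_1\circ\tau=-g_2, \quad g_2\circ\tau=-g_1.
\end{equation}
In particular each involution interchanges $D_1$ and $D_2$.

Let $T_0,T_\infty$ be the lines $t=0,\infty$, and let $H_0,H_\infty$ be the lines $s=0,\infty$. We call their four crossings the \textit{corners}. Let $x_1,\ldots,x_4$ be the points $\{s=0,\ b=0\}$ and $\{s=\infty,\ a=0\}$.

The discriminant of $P$ with respect to $s$ is $t^2(4t^4+5t^2+4)$. It follows that $D_1$ is singular only at $(0,0)$ and $(\infty,\infty)$, which are interchanged by $\sigma\tau$. The tangent cone at $(0,0)$ is $s^2=t^2$. So both points are nodes, with branches transversal to the lines through them. Elsewhere $D_1$ meets the four lines only at the $x_i$, and transversally. By symmetry $D_2$ has nodes at the other two corners, and it passes through the same points $x_i$.

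To find the remaining points of $D_1\cap D_2$ we use
\begin{align*}
t^2P+Q&=(1+t^2)\big(t^2s+b(1-t^2)\big),\\
P+t^2Q&=(1+t^2)\,s\,\big(a(1-t^2)s+t^2\big).
\end{align*}
There are none over $t=\pm1$, and there are two over each of $t=\pm i$. For $t^4\ne 1$, elimination of $s$ gives $ab(1-t^2)^2=t^4$. In terms of $w=t^2+t^{-2}$ this reads $w^2-w-3=0$, and it gives eight points. Together with the $x_i$ we have $16=D_1\cdot D_2$ distinct points. So all the intersections are transversal.
\medskip

\textbf{The cover.} Let $W$ be the blow-up of $\P^1\times\P^1$ at the corners and at the $x_i$. On $W$ the curves $D_1$ and $D_2$ are smooth and transversal. The four lines are disjoint from each other and from $D_1+D_2$, and
$$T_0^2=T_\infty^2=-2, \qquad H_0^2=H_\infty^2=-4.$$
Let $Y$ be the normalization of $W$ in the field extension of degree $4$ given by
$$z_1^2=g_1, \qquad z_2^2=g_2.$$
Both $g_1$ and $g_2$ have odd order along the four lines and even order along the eight exceptional curves. Hence $Y\to W$ is branched, with index $2$, exactly along $D_1$, $D_2$ and the four lines. Over a point of $D_1\cap D_2$ the functions $z_1,z_2$ are local coordinates. So $Y$ is smooth.

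The reduced preimage of each line is an \'etale double cover of $\P^1$, so it splits into two curves. Over $T_0+T_\infty$ we get four disjoint $(-1)$-curves. Over $H_0+H_\infty$ we get four disjoint $(-2)$-curves $Z_1,\ldots,Z_4$. Let $Y\to\tilde S$ be the contraction of these $(-1)$-curves. The function $t$ defines a morphism $f\colon\tilde S\to\P^1$, and the $Z_i$ are sections of $f$. Let $F$ be a general fiber, and let $F_0,F_\infty$ be the fibers over $0,\infty$.
\medskip

\textbf{Positivity of $K$.} Consider the rational $2$-form
$$\omega=\frac{dt\wedge ds}{s\,z_1z_2}, \qquad \text{with} \quad \omega^{\otimes 2}=\frac{t^2\,(dt\wedge ds)^{\otimes 2}}{PQ}.$$
On $\P^1\times\P^1$ the divisor of $\omega^{\otimes2}$ is $2T_0+2T_\infty-D_1-D_2$. The curve $D_1+D_2$ has multiplicity $2$ at each of the eight centers. So on $W$ the divisor of $\omega^{\otimes 2}$ is twice the sum of the full fibers over $t=0,\infty$, minus $D_1+D_2$. Pulling back to $Y$, adding the ramification, and pushing down to $\tilde S$, we obtain
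\begin{equation} \label{canonical}
\operatorname{div}(\omega)=F_0+F_\infty+Z_1+Z_2+Z_3+Z_4.
\end{equation}
Thus $K_{\tilde S}\sim 2F+\sum Z_i$, with $K_{\tilde S}\cdot Z_i=0$ and $K_{\tilde S}\cdot F=4$. Hence $K_{\tilde S}$ is nef and $K_{\tilde S}^2=8$.
\medskip

\textbf{The free action.} By \eqref{symmetry}, the formulas
\begin{align*}
\sigma(t,s,z_1,z_2)&=(1/t,\,-s,\,z_2/t,\,z_1/t),\\
\tau(t,s,z_1,z_2)&=(-t,\,1/s,\,iz_2,\,-iz_1)
\end{align*}
define involutions of $Y$ and of $\tilde S$. They commute, and
$$\sigma\tau(t,s,z_1,z_2)=(-1/t,\,-1/s,\,iz_1/t,\,-iz_2/t).$$
We check that $\Gamma=\langle\sigma,\tau\rangle$ acts freely on $\tilde S$. Put $u=z_1/z_2$, so that $u^2=P/Q$.

A fixed point of $\sigma$ lies over $t=\pm1$ and $s\in\{0,\infty\}$. There $u^2=-1$. Since $u\circ\sigma=1/u$, no such point is fixed.

A fixed point of $\sigma\tau$ lies over $t^2=s^2=-1$. There $g_1=g_2=t(1+2s/t)\ne 0$, and $\sigma\tau$ changes the sign of exactly one of $z_1,z_2$. So no such point is fixed.

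The fixed points of $\tau$ on $W$ lie on $T_0+T_\infty$. On $T_0$ we have $P/Q=s^2$, so the two curves of $Y$ over $T_0$ are given by $u/s=1$ and $u/s=-1$. Since $(u/s)\circ\tau=-s/u$, they are interchanged by $\tau$. Conjugating by $\sigma$, the same holds over $T_\infty$. So $\tau$ has no fixed point on $\tilde S$.

Therefore $S=\tilde S/\Gamma$ is a minimal surface of general type with $K^2=2$. A fixed point free involution cannot preserve a smooth rational curve. So the $Z_i$ form one orbit, and their image is a $(-2)$-curve $Z\subset S$.
\medskip

\textbf{The fixed component.} We have $\sigma^*\omega=-\omega$ and $\tau^*\omega=\omega$. The form $dt/t$ transforms with the same signs. By \eqref{canonical}, $\omega\otimes dt/t$ is then a $\Gamma$-invariant section of $\O_{\tilde S}(K_{\tilde S})\otimes f^*\Omega^1_{\P^1}$ with divisor $\sum Z_i$. Hence the pullback of $\O_S(Z-K)$ is equivariantly isomorphic to $f^*\Omega^1_{\P^1}$, and
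$$H^1(S,Z-K)=H^1(\tilde S,f^*\Omega^1_{\P^1})^\Gamma.$$
The map $H^1(\P^1,\Omega^1_{\P^1})\to H^1(\tilde S,f^*\Omega^1_{\P^1})$ is injective, because $f$ has a section. The group $\Gamma$ acts trivially on its source. So $H^1(S,Z-K)\ne0$, and by duality $H^1(S,2K-Z)\ne 0$. In the exact sequence
$$H^0(2K)\to H^0(\O_Z)=\C\to H^1(2K-Z)\to H^1(2K)=0$$
the first map must then be zero. Thus $Z$ is a fixed component of $|2K|$. In particular $p_g(S)=0$, by the results recalled in \S \ref{s1}.

\section{$K^2=3$} \label{s5}

Suppose $V\ne 0$. By Proposition \ref{nodal} we have $K\cdot V>0$, so $K\cdot M\le 5$. The surface $\Sigma$ spans $\P^3$.

We first show that $\Sigma$ is not a quadric. If it is, then a general pair of incident lines on $\Sigma$ is a plane section. So some member of $|M|$ contains two distinct irreducible curves, each of which moves in a pencil. One of them, say $C$, has $K\cdot C\le 2$. Since $C^2\ge 0$, parity and the index theorem give $K\cdot C=2$ and $C^2=0$. Then $C$ is a fiber of a fibration of genus $2$, against Xiao's second theorem.

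Hence $\deg\Sigma\ge 3$. If $\varphi$ is birational, then $\deg\Sigma\ge 5$, because $S$ is of general type. By \eqref{degree} we get $M^2\ge 5$, and equality forces $\varphi$ to be a birational morphism onto a quintic. Parity and the index theorem leave the types $[5,5]$ and $[5,7]$.

\subsection{$[5,5]$}

A general member of $|M|$ is a smooth curve of genus $6$. It maps birationally onto a plane section of the quintic $\Sigma$, whose arithmetic genus is also $6$. So the general plane section is smooth. Then $\Sigma$ is a hypersurface with isolated singularities, hence normal and Gorenstein, and $K_\Sigma$ is the hyperplane class. This contradicts Lemma \ref{adjoint}(2).

\subsection{$[5,7]$}

Put $L=M-K$. We compute
$$L^2=0, \qquad K\cdot L=2, \qquad V^2=-1, \qquad K\cdot V=1.$$
We have $h^0(M)=4$ and $\chi(\O_S(M))=2$. Also $h^2(M)=h^0(K-M)=0$. So by duality
$$h^1(-L)=h^1(M)=2.$$

We now verify the hypothesis of Lemma \ref{stable}. Suppose that $D>0$ has $K\cdot D\le 1$ and $D^2\ge L\cdot D$. By the index theorem and parity, $D^2\le -1$. Since $M$ is nef,
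$$-1\ \ge\ D^2\ \ge\ M\cdot D-K\cdot D\ \ge\ -1.$$
Thus $D^2=-1$, $M\cdot D=0$, and $K\cdot D=1$. It follows that $V\cdot D=2$. Then $(V+D)^2=2$ and $K\cdot(V+D)=2$, which contradicts the index theorem.

So $\E_e$ is stable for every $0\ne e\in H^1(-L)$. Proposition \ref{key} gives
$$7=K^2+2K\cdot L\ge 8,$$
which is absurd. We conclude that $V=0$ when $K^2=3$.

\section{Overview of bicanonical fixed components} \label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
By the results recalled in \S \ref{s1}, we may assume $p_g=0$ and $K^2\le 3$. We proved that $K\cdot V=0$ for $K^2=1,2$ in \S \ref{s3} and \S \ref{s4}, and that $V=0$ for $K^2=3$ in \S \ref{s5}. This gives (1). Together with Proposition \ref{nodal}, it gives (2). The last assertion is \S \ref{example}.
\end{proof}

The table shows, for $p_g=0$, which irreducible curves $C$ can be fixed components of $|2K|$.

\begin{center}
\begin{tabular}{|c|c|c|c|}
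\hline
$K^2$ & $K\cdot C>0$ & $K\cdot C=0$ & {\bf Reference} \\
\hline
$1$ & no & not decided here & \cite{M76}, \S \ref{s3} \\
$2$ & no & yes & \S \ref{s4} \\
$3$ & no & no & \S \ref{s5} \\
$4$ & no & no & \cite{W95,L00} \\
$\ge 5$ & no & no & \cite{R88} \\
\hline
\end{tabular}
\end{center}
\bigskip

Three comments complete the picture.

\textbf{(1)} On the canonical model of any surface of general type, the general bicanonical curve is reduced and irreducible. When the bicanonical image is a surface, this follows from Theorem \ref{main}(1) and Bertini's theorem. By \cite{X85a} the only other case is $p_g=0$ and $K^2=1$. There $q=0$ and $h^0(M)=2$, so the general member of $|M|$ is again reduced and irreducible.

\textbf{(2)} Theorem \ref{main}(2) applies to every simply connected minimal surface of general type with $K^2\ge 2$, for instance to those of Lee and Park \cite{LP07}.

\textbf{(3)} We do not know whether a $(-2)$-curve can be fixed when $K^2=1$. In that case $(K-Z)^2=-1$ for a fundamental cycle $Z$, so the extension in Proposition \ref{nodal} satisfies Bogomolov's inequality strictly.

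\end{document}
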